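\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\Pin}{\mathrm{Pin}^+}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Circle actions and exotic Einstein four-manifolds]{Circle actions with isolated fixed points\\ and exotic Einstein four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
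\maketitle

\section*{Abstract}
\begin{quote}
{\footnotesize
We construct Einstein metrics of positive scalar curvature on closed four-manifolds, invariant under circle actions which are free away from finitely many fixed points. The signs of these points can be arranged so as to change the smooth structure of a quotient. There are the following applications:\\
(i) for infinitely many $n$, the manifolds $\RP^4\#n(S^2\times S^2)$ and $\RP^4\#K3\#(n-11)(S^2\times S^2)$, which are homeomorphic but not diffeomorphic, both carry Einstein metrics of positive scalar curvature;\\
(ii) every closed non-orientable smooth four-manifold with fundamental group $\Z_2$ and $w_2=0$ carries such a metric after connected sum with a suitable number of copies of $S^2\times S^2$;\\
(iii) the orbit maps are harmonic morphisms to $S^3$, for metrics on $S^3$ which are continuous, and smooth away from the critical values.}
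\end{quote}

\section*{Introduction}

A circle action on a closed oriented four-manifold which is free away from finitely many fixed points attaches a sign to each of them, and these signs add up to zero. Pantilie and Wood \cite{PW} used this to restrict the topology of the domain of a harmonic morphism. They went on to show that, under various further hypotheses, a compact Einstein four-manifold with a non-constant harmonic morphism to a three-manifold is flat. Behind these results lies the question of which Einstein four-manifolds admit circle actions of this kind.

In this paper we show that the answer includes exotic manifolds. Suppose that the orbit space is $S^3$, and that a reflection of $S^3$ lifts to a free involution. Although the sum of all the signs is zero, their sum over a hemisphere need not be. Modulo $16$ and up to sign, it is a smooth invariant of the quotient (Theorem \ref{thm:top}). We construct invariant Einstein metrics for which this partial sum is any large integer (Theorem \ref{thm:einstein}). It follows that if $Y$ is a closed non-orientable smooth four-manifold with $\pi_1(Y)=\Z_2$ and $w_2(Y)=0$, then $Y\#n(S^2\times S^2)$ has an Einstein metric of positive scalar curvature for infinitely many $n$ (Theorem \ref{thm:stable}). Our main consequence is that \emph{there are infinitely many pairs of closed four-manifolds which are homeomorphic but not diffeomorphic, and which both carry Einstein metrics of positive scalar curvature} (Corollary \ref{cor:exotic}).

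As far as we know, no such pair was known before. In higher dimensions, many exotic spheres have positive Einstein metrics \cite{BGK}. In dimension four, there are homeomorphic manifolds with Einstein metrics of opposite signs \cite{Kot}. Until recently, only finitely many closed four-manifolds were known to have positive Einstein metrics. Infinite families with two-torus symmetry have now been found by Ozuch \cite{Oz}, Li and Sun \cite{LS}, Broder and Lafuente \cite{BL}, and Chu and Stern \cite{ChS}; those manifolds are connected sums of standard pieces. In particular, the universal covers of our examples, which are connected sums of copies of $S^2\times S^2$, were already known to have positive Einstein metrics. What is new is a family of metrics whose isometries include exotic involutions. The exotic pairs themselves are due to Kreck \cite{Kr1}. Our examples are non-orientable, and we obtain nothing about orientable exotic pairs.

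The metrics are obtained by gluing. We join two pieces of an explicit Einstein metric along the Clifford torus in $S^3$. The resulting metric has a crease, which we resolve by a fine lattice of Taub--NUT spaces of both orientations. Several ideas here come from elsewhere. Foscolo \cite{Fos} glued Taub--NUT spaces into collapsing circle bundles, and Hein, Sun, Viaclovsky and Zhang \cite{HSVZ} used walls of them, in both cases for hyperk\"ahler metrics. The lattice on the Clifford torus is modelled on the minimal surface doubling of Kapouleas and Yang \cite{KY}. The conditions at the crease are those for a thin shell in relativity \cite{Isr}, and we identify the limiting linear problem by oscillating test functions, as in \cite{CM}. For a different gluing construction with positive Einstein constant, see \cite{LR}.

Finally, we return to harmonic morphisms (Theorem \ref{thm:hm}), and explain why the metric on the codomain cannot be smooth at the critical values.

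\section{A smooth invariant of circle actions with isolated fixed points}

Mark $i+j$ interior points $x$ of a closed three-ball, and give $i$ of them the sign $\epsilon(x)=1$ and the others the sign $\epsilon(x)=-1$. Over their complement, take the circle bundle whose Chern number on a small sphere about $x$ is $\epsilon(x)$. Near $x$ this bundle is the Hopf map $\R^4\setminus0\to\R^3\setminus0$. Adding one point over each $x$ therefore gives a compact four-manifold $W_{i,j}$, with a circle action which is free away from $i+j$ fixed points.

Let $P_{i,j}$ be obtained from $W_{i,j}$ by identifying each boundary point $y$ with $(-1)\cdot y$. For example, $P_{1,0}=\RP^4$. The double of $W_{i,j}$ has orbit space $S^3$, and $P_{i,j}$ is its quotient by a free involution which covers a reflection.

Let $\cC$ be the class of closed connected non-orientable smooth four-manifolds $Y$ with $\pi_1(Y)=\Z_2$ and $w_2(Y)=0$. We use the following facts.
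\begin{enumerate}
\item[(A)] The bordism group $\Omega_4^{\Pin}$ is $\Z_{16}$. It is generated by $\RP^4$, and the $K3$ surface represents $8$. Each $Y\in\cC$ has two $\Pin$ structures, and their classes are opposite; we denote them by $\pm q(Y)$. See \cite{KT}, \cite{Sto}.
\item[(B)] If $Y,Y'\in\cC$ and $q(Y)=\pm q(Y')$, then $Y$ and $Y'$ become diffeomorphic after connected sum with suitable numbers of copies of $S^2\times S^2$. See \cite{Kr2}, \cite{HKT}.
\end{enumerate}

The result of this section identifies the manifolds $P_{i,j}$.

\begin{thm} \label{thm:top}
Let $i>j\geq0$.

{\rm (i)} $P_{i,j}$ belongs to $\cC$, has Euler number $i+j$, and satisfies $q(P_{i,j})=\pm(i-j)$. Its universal cover is $\#(i+j-1)(S^2\times S^2)$.

{\rm (ii)} For each $Y\in\cC$ there is a $j_0$ with the following property. If $j\geq j_0$ and $i-j\equiv\pm q(Y)\pmod{16}$, then $P_{i,j}$ is diffeomorphic to $Y\#n(S^2\times S^2)$, where $2n=i+j-\chi(Y)$.
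\end{thm}
\begin{proof}
Write $P=P_{i,j}$. The fundamental group of the circle bundle is generated by a fibre, and a fibre contracts to a fixed point. So $W_{i,j}$ and its double are simply connected, and $\pi_1(P)=\Z_2$. The Euler number is the number of fixed points.

A reflection acts on $TS^3\oplus\R=\R^4$ with one eigenvalue $-1$. Hence, away from the fixed points, $TP\oplus\R\cong\R^4\oplus\det TP$. A $\Pin$ structure is a spin structure on $TP\oplus3\det TP$, and the sum of four copies of a line bundle has a canonical spin structure. We thus get a $\Pin$ structure, which extends over the fixed points. So $P\in\cC$.

Inserting two nearby points of opposite sign replaces a neighbourhood $S^1\times D^3$ of a free orbit by $D^2\times S^2$. The orbit is null-homotopic and $w_2$ remains zero, so
\begin{equation} \label{e:stab}
P_{i+1,j+1}\cong P_{i,j}\#(S^2\times S^2)\;.
\end{equation}
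The same argument, starting from $S^4$, identifies the universal cover.

Next we recall the circle sum of \cite{HKT}. Fix a $\Pin$ structure on $\RP^4$, of class $1$, and let $E$ be the complement of a tubular neighbourhood of $\RP^1$. Given $Y\in\cC$ with a $\Pin$ structure, remove a tubular neighbourhood of an orientation-reversing circle. Glue in $E$ by a bundle isomorphism which matches the $\Pin$ structures, and call the result $Y^+$. It is $\Pin$ bordant to $Y\sqcup\RP^4$.

This operation is well defined. Indeed, any two such circles are isotopic, and two bundle isomorphisms differ by a loop in $O(3)$. The non-contractible loops do not match the $\Pin$ structures. The constant loops extend to projective maps of $\RP^4$, which preserve $E$ and are isotopic to the identity. In particular, the operation commutes with connected sum with $S^2\times S^2$. Put $Y_1=\RP^4$ and $Y_{l+1}=Y_l^+$, so that $Y_l$ has class $l$.

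We claim that $P_{l,0}\cong Y_l$. Arrange the $l$ marked points to be permuted cyclically by a rotation of the ball. Surround them by disjoint half-balls, meeting the boundary sphere, which are permuted in the same way. The preimage of each half-ball in $P_{l,0}$ is a copy of $E$. Thus $P_{l,0}$ arises from $P_{0,0}$ by $l$ circle sums with $\RP^4$. The rotation lifts to $P_{l,0}$ and preserves the $\Pin$ structure found above. So all the copies of $E$ inherit the same structure, which we may suppose to be the fixed one. The first circle sum gives $P_{1,0}=Y_1$, and the claim follows. Together with \eqref{e:stab}, this proves (i).

By (B), there is an $n_0$ for which
$$Y_{l+16}\#n_0(S^2\times S^2)\cong Y_l\#(n_0+8)(S^2\times S^2)$$
when $l=1$. This diffeomorphism preserves the $\Pin$ structures, because $1\neq-1$ in $\Z_{16}$. Applying the operation ${}^+$ repeatedly, we get the same relation for every $l\geq1$. Hence, for $j\geq n_0$, the manifold $P_{i,j}$ is the connected sum of some $Y_l$, where $1\leq l\leq16$ and $l\equiv i-j$, with at least $j$ copies of $S^2\times S^2$. Now apply (B) to $Y_l$ and $Y$ to obtain (ii).
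\end{proof}

\section{Two model metrics}

We take the Einstein constant to be $\Lambda=4/3$. For a symmetric two-tensor $k$ put $\bar k=k-\frac12(\tr k)g$ and $Bk=-\dv\bar k$. For a one-form $\xi$ let $\delta^*\xi$ be the symmetric part of $\nabla\xi$. We identify vector fields with one-forms. Recall from \cite{Bes} that
\begin{equation} \label{e:lin}
\Ric'(k)=\tfrac12\Delta_Lk-\delta^*Bk\;,\qquad 2B\delta^*=\nabla^*\nabla-\Ric\;,
\end{equation}
where the Lichnerowicz Laplacian $\Delta_L$ is self-adjoint and commutes with $k\mapsto\bar k$.

Away from the fixed points, a circle-invariant metric has the form $g=H^{-1}\theta^2+Hh$. Here $\theta$ is a connection form, and $H$ and $h$ are a function and a metric on the base. Put $\gamma=*_hd\theta$. If $e_0$ is a unit vertical vector and $X$ is horizontal, the Kaluza--Klein formulae read
\begin{equation} \label{e:KK}
\begin{split}
\Ric(e_0,e_0)&=\tfrac12H^{-1}\bigl(\Delta_h\log H+H^{-2}|\gamma|_h^2\bigr)\;,\\
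\Ric(e_0,X)&=\pm\tfrac12H^{1/2}\bigl(*_hd(H^{-2}\gamma)\bigr)(X)\;,\\
\Ric(X,X)&=\Ric_h(X,X)-\tfrac12H^{-2}\bigl(dH(X)^2-\gamma(X)^2\bigr)\\
&\qquad-\Ric(e_0,e_0)\,H|X|_h^2\;.
\end{split}
\end{equation}

Our first model is the \emph{Taub--NUT metric} on $\R^4$. For it, $h$ is Euclidean, $H=c+m/r$ with $c,m>0$, $\gamma=\pm dH$, and the fibres have period $4\pi m$ (see \cite{GH}). It is hyperk\"ahler. The linear coordinates $x_1,x_2,x_3$ on the base are harmonic functions. So their Hessians satisfy $\Delta_L\nabla^2x_j=0$, and they decay like $r^{-2}$.

\begin{lem} \label{lem:TN}
Let $k$ be a circle-invariant symmetric two-tensor on Taub--NUT space with $\Delta_Lk=0$ and $k/(1+r)\in L^2$. Then $k$ is a linear combination of the $\nabla^2x_j$.
\end{lem}
\begin{proof}
The decay allows us to integrate by parts using cut-off functions. Thus the harmonic function $\tr k$ vanishes. Using the three parallel K\"ahler forms, we regard $k$ as a triple of invariant two-forms $\zeta$ of the opposite duality. Each is annihilated by the Hodge Laplacian, and so is closed. Each tends to zero at infinity, by elliptic estimates.

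Contracting $\zeta$ with the Killing field gives $df$ for a smooth invariant function $f$, and $\zeta=\theta\wedge df\pm H*_hdf$. For this duality, $d\zeta=0$ says that $Hf$ is harmonic on $\R^3\setminus0$. Now $Hf$ is $O(1/r)$ at the origin and $o(r)$ at infinity, so it is a combination of $1$ and $1/r$. As constant $f$ gives $\zeta=0$, the forms $\zeta$ span a space of dimension at most one. Hence the tensors $k$ span a space of dimension at most three.
\end{proof}

The second model lives over $S^3\subseteq\mathbb C^2$. Put $\alpha=\arg z_1$ and $\beta=\arg z_2$. The Clifford torus, which we call the \emph{wall}, divides $S^3$ into two solid tori, the \emph{sides}. Their core circles are the \emph{axes}. Let
$$A_1=\sin s\,\cos^{-1/3}s\;,\qquad A_2=A_3=\cos^{2/3}s\;,\qquad v=A_1A_2A_3\;,$$
and $\kappa_j=A_j'/A_j$. Then
\begin{equation} \label{e:ode}
(v\kappa_j)'=-\Lambda v\quad(j=1,2,3)\;,\qquad \sum_jA_j''/A_j=-\Lambda\;.
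\end{equation}
These are the Einstein equations for $ds^2+\sum A_j^2dy_j^2$; the solution is a Kottler metric. We have
\begin{equation} \label{e:kappa}
\kappa_1+3\kappa_2=\cot s-\tfrac53\tan s\;,\qquad \kappa_1-\kappa_2=2/\sin2s\;.
\end{equation}
Let $T\in(0,\pi/2)$ be the zero of $\kappa_1+3\kappa_2$, so that $\tan^2T=3/5$. Put $L=A_1(T)$ and $\mu=-2\kappa_2(T)>0$. Over the side containing the axis $z_1=0$, define
$$g_0=ds^2+A_1(s)^2d\alpha^2+\frac{A_2(s)^2}{A_2(T)^2}\bigl(L^2d\beta^2+\theta^2\bigr)\;,\qquad0\leq s\leq T\;,$$
where $\theta$ is flat and $s=0$ on the axis. Over the other side use the same formula with $\alpha$ and $\beta$ interchanged. Then $g_0$ is continuous, and on each side it is smooth and Einstein.

Write $g_0=H_0^{-1}\theta^2+H_0h_0$. Let $t$ be the signed $h_0$-distance from the wall, which we use as a smooth coordinate across it. We write $[f]=f(0+)-f(0-)$. By the choice of $T$, the metric $h_0$ is $C^1$, while $H_0=1-\mu|t|+O(t^2)$.

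\begin{defn}
Let $H>0$ be a function and $h=N^2dt^2+h_1^2d\alpha^2+h_2^2d\beta^2$ a metric on $S^3$. Suppose that both depend only on $t$, are continuous, and are smooth on each closed side. The pair $(H,h)$ is \emph{admissible} if $h$ is $C^1$ and
$$[H']=-2\mu_h\;,\qquad\text{where}\quad\mu_h=\mu L^2N/(h_1h_2)\,\big|_{t=0}\;.$$
An \emph{admissible variation} is the derivative of $H^{-1}\theta^2+Hh$ along a path of admissible pairs through $(H_0,h_0)$.
\end{defn}

In the rest of this section all operators are those of $g_0$, and integrals are taken over the two open sides. Put $\Box=\nabla^*\nabla-\Lambda$. On fields $X=X^t(t)\partial_t$ we have $\Box X=-d\dv X-2\Lambda X$. So, for two such fields which are smooth on each side,
\begin{equation} \label{e:green}
\int\la Y,\Box X\ra-\la\Box Y,X\ra=\text{const}\cdot\bigl[Y^t\dv X-X^t\dv Y\bigr]\;.
\end{equation}

\begin{lem} \label{lem:vector}
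On each side, the smooth solutions of $\Box X=0$ of the form $X^t(t)\partial_t$ are the multiples of one solution, which vanishes only on the axis. Hence the solutions which are continuous across the wall are the multiples of a field $\xi_0$ with $\xi_0^t>0$ away from the axes.
\end{lem}
\begin{proof}
For $X=y(s)\partial_s$ the equation is $(vy')'=(\kappa_1^2+2\kappa_2^2-\Lambda)vy$. Its solutions which are regular at $s=0$ are the multiples of one with $y\sim s$. By \eqref{e:ode}, $(vA_1')'=(\kappa_1^2-\Lambda)vA_1$. Therefore $\bigl(vA_1^2(y/A_1)'\bigr)'=2\kappa_2^2vA_1y$, and so $y/A_1$ is positive and increasing.
\end{proof}

Fix a small $t_0>0$. Fix also a non-zero smooth one-form $\omega=\omega_t(t)dt$, with $\omega_t\geq0$, supported in $t>2t_0$ and away from the axis. Then $\int\la\xi_0,\omega\ra>0$. Let $\Pi$ be the $L^2$-orthogonal projection onto $\omega^\perp$.

\begin{lem} \label{lem:limit}
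Let $k$ be a diagonal tensor depending only on $t$, continuous, and smooth on each closed side. Suppose that
\begin{equation} \label{e:weak}
\int\la\bar k,\Ric'(\varphi)-\Lambda\varphi\ra+\int\la\Pi Bk,B\varphi\ra=0
\end{equation}
for every admissible variation $\varphi$. Then $k=0$.
\end{lem}
\begin{proof}
If $X=X^t\partial_t$ is smooth and $X^t(0)=0$, then $\varphi=2\delta^*X$ is admissible. For it, \eqref{e:weak} reads $\int\la\Pi Bk,\Box X\ra=0$. By \eqref{e:green}, $\Pi Bk$ is annihilated by $\Box$ on each side and is continuous. It is thus a multiple of $\xi_0$ orthogonal to $\omega$, so $\Pi Bk=0$. Taking $\varphi$ supported away from the wall now gives $\Ric'(k)=\Lambda k$ on each side.

We next find the conditions on $k$ at the wall. Put $u_1=\log h_1$, $u_2=\log h_2$ and $u_3=\log H$. For our metrics, the Einstein equations are the Euler--Lagrange equations of the reduced Einstein--Hilbert Lagrangian
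$$\frac{h_1h_2}{N}\Bigl(2u_1'u_2'-\tfrac12u_3'^2\Bigr)-2\Lambda HNh_1h_2\;.$$
Let $\pi_j$ be its derivative with respect to $u_j'$. Admissible pairs satisfy
\begin{equation} \label{e:junction}
[\pi_1]=[\pi_2]=0\;,\qquad[\pi_3]=2\mu L^2e^{-u_3}\;.
\end{equation}
Denote first variations by a dot. Green's formula turns \eqref{e:weak} into
$$\sum_j\dot u_j(\varphi)\,[\dot\pi_j(k)]-\dot u_j(k)\,[\dot\pi_j(\varphi)]=0\;.$$
The values $\dot u_j(\varphi)$ at the wall are arbitrary, and $\varphi$ satisfies the linearization of \eqref{e:junction}. It follows that $k$ satisfies it too.

On each side, subtract from $k$ a tensor $2\delta^*X_\pm$, with $X_\pm$ a smooth multiple of $\partial_s$, so as to remove the $ds^2$ component. The first equations in \eqref{e:ode} add up to $v''=-4v$, so $\dot v$ is a constant multiple of $v$. The same equations then show that each $\dot A_j/A_j$ is constant. For $j=1$ the constant is zero, by smoothness at the axis. Thus, up to reparametrization, $k$ only varies the lengths $T_\pm$ of the two sides and, on each side, the scale factors in front of $A_2$ and $A_3$.

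In these terms \eqref{e:junction} reads
\begin{gather*}
(\kappa_1+\kappa_2)(T_\pm)+2\kappa_2(T_\mp)=0\;,\\
-\kappa_2(T_+)-\kappa_2(T_-)=\mu L^2\lambda_3/(\lambda_1\lambda_2)\;,
\end{gather*}
where $\lambda_1^2,\lambda_2^2,\lambda_3^2$ are the coefficients of $d\alpha^2,d\beta^2,\theta^2$ at the wall. The linearization of the first pair of equations has determinant $(\kappa_1'+3\kappa_2')(\kappa_1'-\kappa_2')$, evaluated at $T$. By \eqref{e:kappa} this is non-zero, since $T\neq\pi/4$. So $\dot T_\pm=0$. As $\lambda_1=A_1(T_-)$ and $\lambda_2=A_1(T_+)$, we get $\dot\lambda_1=\dot\lambda_2=0$. The last equation gives $\dot\lambda_3=0$. Hence none of the scale factors varies.

Therefore $k=2\delta^*X$ on each side, with $X^t(0\pm)=0$. Since $k$ is continuous, so is $\dv X$. The equation $\Pi Bk=0$ says that $\Box X$ is a multiple of $\omega$. Taking $Y=\xi_0$ in \eqref{e:green} shows that this multiple is zero. Then $X=0$ by Lemma \ref{lem:vector}.
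\end{proof}

\section{Gluing in a lattice of fixed points}

Let $a,b$ be large integers with $\frac12\leq a/b\leq2$. Put
$$\eta=1/a\;,\qquad m=\pi\mu L^2/(ab)\;,$$
so that $m$ is comparable to $\eta^2$. Constants $C,c>0$ will be independent of $a$ and $b$. Let $\Sigma$ consist of the $2ab$ points of the wall with
$$\alpha=(i+\tfrac12)\pi/a\;,\qquad\beta=2\pi j/b\qquad(i,j\in\Z)\;,$$
and give such a point $x$ the sign $\epsilon(x)=(-1)^i$. The signs add up to zero. As in Section 1, they determine a closed four-manifold $M=M_{a,b}$ with a circle action, with orbit space $S^3$ and with fixed point set $\Sigma$.

Let $\Gamma\subseteq O(4)$ be generated by the reflections
$$\alpha\mapsto-\alpha\;,\qquad\alpha\mapsto\pi/a-\alpha\;,\qquad\beta\mapsto-\beta\;,\qquad\beta\mapsto2\pi/b-\beta\;.$$
It acts transitively on $\Sigma$. The first reflection reverses the signs and the others preserve them.

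Given an admissible pair $(H,h)$ near $(H_0,h_0)$, we now construct a smooth metric on $M$. Let $e$ be the flat metric on $\R\times T^2$ obtained by freezing the coefficients of $h$ at $t=0$. Near the wall, let $r$ be the $e$-distance to $\Sigma$. On $M$, let $\rho$ be $m$ plus the $h_0$-distance in $S^3$ to $\Sigma$. We write $O(f)$ for a quantity whose derivatives of each order $j\geq0$ are bounded by $C_jf\rho^{-j}$. Fix a cut-off function $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

Let $G$ and $\Psi$ be the solutions on $\R\times T^2$ of
$$-\Delta_eG=4\pi m\sum_{x\in\Sigma}\delta_x\;,\qquad-\Delta_e\Psi=4\pi m\sum_{x\in\Sigma}\epsilon(x)\delta_x$$
for which $G+\mu_h|t|$ and $\Psi$ decay at infinity. They exist by the choice of $m$. Rescaling by $1/\eta$ and using Fourier series gives the following. For $|t|\geq\eta$, the derivatives of order $j$ of $G+\mu_h|t|$ and $\Psi$ are at most $C_j\eta^{1-j}\exp(-c|t|/\eta)$. For $|t|\leq2\eta$, both $G$ and $\Psi$ are $O(m/r)$. Near $x\in\Sigma$, since both functions are even about $x$,
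\begin{equation} \label{e:expand}
G=m/r+c_1+O(r^2/\eta)\;,\qquad\epsilon(x)\Psi=m/r+c_2+O(r^2/\eta)\;,
\end{equation}
with constants $|c_1|,|c_2|\leq C\eta$. The construction has three steps.

\smallskip
(1) The function $S=H+\mu_h|t|$ and the metric $h$ are $C^1$. Smooth them by interpolating, with the cut-off $\chi(|t|/\eta)$, between them and their one-jets at $t=0$. The results $\tilde S,\tilde h$ have bounded second derivatives. Put
$$\tilde H=\tilde S-\mu_h|t|+\chi(|t|/t_0)\,(G+\mu_h|t|)\;.$$

(2) On $|t|\geq\eta$, the closed form $*_ed\Psi$ has an exponentially decaying primitive, given by its Fourier series. Multiplying this primitive by $\chi(|t|/t_0)$ gives a closed form $\tilde F$ on $S^3\setminus\Sigma$.

(3) Near $x\in\Sigma$ we have
$$\tilde H=H(0)+c_1+m/r+O(r)\;,\qquad\tilde h=e+O(r)\;,$$
and $\tilde F=\epsilon(x)*_ed(m/r)+d\zeta$ with $\zeta=O(r^2/\eta)$. Multiply the two remainders, and $\zeta$, by $1-\chi(r/2m)$. Call the results $\hat H,\hat h,\hat F$.

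\smallskip
We orient $S^3$ so that the periods of $\hat F$ are those of our circle bundle, with fibre period $4\pi m$. Choose a connection $\theta$ with $d\theta=\hat F$, and put
$$\hat g(H,h)=\hat H^{-1}\theta^2+\hat H\hat h\;.$$
On $r\leq m$ this is a Taub--NUT metric, so it is smooth on $M$. On $|t|\geq t_0$ it equals $H^{-1}\theta^2+Hh$, with $\theta$ flat.

All the steps can be carried out equivariantly. Then $\alpha\mapsto-\alpha$ preserves $\hat F$, and the other generators of $\Gamma$ change its sign. Since $S^3\setminus\Sigma$ is simply connected, each element of $\Gamma$ lifts to $M$ so as to take $\theta$ to $\pm\theta$. These lifts form a compact group $\tilde\Gamma$ of isometries, an extension of $\Gamma$ by the circle. From now on, \emph{invariant} means $\tilde\Gamma$-invariant.

Put $\hat g=\hat g(H_0,h_0)$ and $w=1+m/\rho^2$. Unless stated otherwise, norms and operators are those of $\hat g$.

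\begin{lem} \label{lem:approx}
{\rm (i)} $\Ric(\hat g)-\Lambda\hat g=O(m/\rho^2)$.

{\rm (ii)} For each admissible variation $\varphi$ there is a smooth invariant tensor $\hat\varphi$ on $M$ such that
$$\hat\varphi=O(1)\;,\qquad\nabla\hat\varphi=O(w)\;,\qquad\Ric'(\hat\varphi)=O(w)\;.$$
Away from the wall, $\hat g\to g_0$ and $\hat\varphi\to\varphi$ smoothly as $a\to\infty$.
\end{lem}
\begin{proof}
We apply \eqref{e:KK} to $\hat g(H,h)$ for any admissible pair. For $r\leq m$ the metric is Ricci-flat.

In the rest of the layer $|t|\leq2\eta$, the function $\hat H$ is bounded above and below, and $m/r^2\geq c$. Here $\hat h=e+O(r)$, and $G$ and $\Psi$ are $e$-harmonic. It follows that $\Ric_{\hat h}$, $\Delta_{\hat h}\hat H$, $\gamma$ and $d\gamma$ are all $O(m/r^2)$. Moreover, $d\hat H=\pm\gamma+O(1)$, the sign being that of the nearest point of $\Sigma$. Hence $d\hat H^2-\gamma^2$ and $d\hat H\wedge\gamma$ are $O(m/r^2)$. So the Ricci tensor is $O(m/r^2)$ in the layer.

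For $|t|\geq\eta$ we have $\hat h=h=e+O(|t|)$. Using harmonicity again, we find that $\hat H-H$, its differential, its $h$-Laplacian, $\gamma$ and $d\gamma$ are all $O(\exp(-c|t|/\eta))$. So the Ricci tensor differs from that of $H^{-1}\theta^2+Hh$ by $O(m/\rho^2)$. This proves (i).

For (ii), apply the construction along a path of admissible pairs with velocity $\varphi$. As $G$ and $\Psi$ depend smoothly on $e$, the estimates above also hold for derivatives along the path. We must only place the metrics on a fixed manifold.

First pull back the data by equivariant diffeomorphisms of $S^3$ which are supported in $r<m$, and which near each point of $\Sigma$ are the diagonal linear maps taking $e$ to its initial value. This does not affect the Ricci tensors, which vanish there. The derivative $\dot F$ of the curvature form now vanishes near $\Sigma$.

It remains to choose $\dot\theta$ with $d\dot\theta=\dot F$. On a ball $r\leq\eta$, the form $*_ed(m/r)$ varies by a Lie derivative along a field of size $O(r)$. Cartan's formula and step (3) therefore give a local primitive which is $O(m/r)$ and vanishes near the centre. Cut off these primitives at $r=\eta$ and subtract their differentials from $\dot F$. The remainder is bounded and smooth on the scale $\eta$, decays exponentially, and has mean zero over each torus $t=\text{const}$. By Fourier series it has a primitive which is $O(\eta\exp(-c|t|/\eta))$. This primitive is exact on the balls $r\leq\eta/2$, so we may take it to vanish near $\Sigma$. After averaging, we obtain an equivariant $\dot\theta=O(m/\rho)$ which vanishes near $\Sigma$. The derivative $\hat\varphi$ of the resulting path of metrics on $M$ has the stated properties.
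\end{proof}

We divide the volume form of $M$ by $4\pi m$, and write $\|\cdot\|$ for the $H^1$ norm. For an invariant function $f$, we then have $\int_M|df|^2=\int_{S^3}|df|_{\hat h}^2$.

\begin{lem} \label{lem:hardy}
For an invariant tensor $k$, the mean of $|k|^2$ over any ball of radius $c\rho(x)$ centred at $x$ is at most $C\|k\|^2$. Consequently, for $R\geq1$,
\begin{gather}
\int\rho^{-2}|k|^2\leq C\eta^{-1}\|k\|^2\;,\qquad\int m\rho^{-2}|k|\leq C\eta\|k\|\;, \label{e:h1}\\
\int w^2|k|^2\leq C\|k\|^2\;,\qquad\int_{Rm\leq\rho\leq1/R}w^2|k|^2\leq\frac CR\|k\|^2\;. \label{e:h2}
\end{gather}
\end{lem}
\begin{proof}
Put $f=|k|$. For $|t|\leq t_0$, the $L^2$ norm of $f$ on the torus at height $t$ is an $H^1$ function of $t$, with norm at most $C\|k\|$. It is therefore bounded. By periodicity, this proves the first assertion for $\rho\geq c\eta$.

Let $f_0$ be the mean of $f$ over a ball $r\leq\eta$ in $S^3$. The $2ab$ such balls are permuted by $\Gamma$. So Hardy's inequality in $\R^3$ gives, on each of them,
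\begin{equation} \label{e:cell}
\int_{r\leq\eta}\rho^{-2}(f-f_0)^2\leq C\int_{r\leq\eta}|df|^2\leq Cm\|k\|^2\;.
\end{equation}
Thus the mean of $(f-f_0)^2$ on the scale $\rho$ is at most $C(m/\rho)\|k\|^2$. This completes the first assertion. The others follow from it, since $\int\rho^{-2}\leq C/\eta$, $\int w^2\leq C$, and $\int_{Rm\leq\rho\leq1/R}w^2\leq C/R$.
\end{proof}

Consider a sequence of invariant one-forms or symmetric two-tensors $k$, bounded in $H^1$, as $a\to\infty$. After passing to a subsequence, it has two weak limits.

The \emph{outer limit} is taken away from the wall. By symmetry it depends only on $t$, and it is a multiple of $dt$ or a diagonal tensor, respectively. It is continuous across the wall. To see this, consider the lines $(\alpha,\beta)=\text{const}$ which stay at distance at least $\eta/2$ from $\Sigma$. They fill a definite proportion of the volume, and the connection coefficients of the obvious orthonormal frame are bounded along them. So the averages of the components of $k$ over these lines are bounded in $H^1(-t_0,t_0)$.

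The \emph{inner limit} $k_*$ is taken near a point of $\Sigma$, after rescaling lengths by $1/m$. It is a tensor on Taub--NUT space. By Lemma \ref{lem:hardy} and \eqref{e:cell}, $|k_*|^2$ has bounded means over the annuli $R\leq r\leq2R$, and $\nabla k_*\in L^2$. If the outer limit is zero then $f_0\to0$, and \eqref{e:cell} gives $k_*/(1+r)\in L^2$. If both limits are zero then $\int w^2|k|^2\to0$, by \eqref{e:h2} and Rellich's theorem.

\section{Einstein metrics with isolated fixed points}

Our aim here is to prove the following existence theorem.

\begin{thm} \label{thm:einstein}
There is an $a_0$ such that, if $a,b\geq a_0$ and $\frac12\leq a/b\leq2$, then $M_{a,b}$ has a smooth $\tilde\Gamma$-invariant metric $g$ with $\Ric(g)=\frac43g$ and $|g-\hat g|\leq C/a$.
\end{thm}

On the balls $r\leq m$, the function $t$ is one of the harmonic coordinates of Taub--NUT space. Up to a factor, $\nabla^2t$ is the only tensor in Lemma \ref{lem:TN} which is invariant under the stabilizer of a fixed point. Put
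$$Z=m^{-1}\chi(r/m)\,\nabla^2t\;.$$
This tensor is invariant and trace-free. Its norm in $H^{-1}$, the dual of the space of invariant $H^1$ tensors, is bounded, and its $L^2$ norm is comparable to $1/m$.

We shall solve
\begin{equation} \label{e:gauged}
\Ric(g)-\Lambda g+\delta_g^*\Pi Bk=\nu Z\;,\qquad g=\hat g+k\;,\qquad\int\la k,Z\ra=0\;,
\end{equation}
for an invariant tensor $k$ and a number $\nu$. The projection $\Pi$ relaxes the usual gauge condition by one dimension, and this will force $\nu$ to vanish. By \eqref{e:lin}, the linearization of the left-hand side is
$$\cL k=\tfrac12\Delta_Lk-\Lambda k-\delta^*(1-\Pi)Bk\;.$$

\begin{prop} \label{prop:linear}
If $a$ is large, $k$ is invariant and $\int\la k,Z\ra=0$, then for every $\nu\in\R$,
$$\|k\|+|\nu|\leq C\|\cL k-\nu Z\|_{H^{-1}}\;.$$
\end{prop}
\begin{proof}
Otherwise there is a sequence, with $a\to\infty$, for which $\|k\|+|\nu|=1$ and the right-hand side tends to zero. We may assume that $\nu\to\nu_*$, and that $k$ has an outer limit $k_\infty$ and an inner limit $k_*$.

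The inner limit satisfies $\frac12\Delta_Lk_*=\nu_*\chi(r)\nabla^2t$. Pair this equation with $\chi(r/R)\nabla^2t$. The Lichnerowicz Laplacian of the latter tensor is $O(R^{-4})$ and is supported in an annulus of volume $O(R^3)$. Letting $R\to\infty$ gives $\nu_*=0$. On a Ricci-flat manifold $B\Delta_L=\nabla^*\nabla B$. So $Bk_*$ is an $L^2$ solution of $\nabla^*\nabla\xi=0$, and hence $Bk_*=0$.

The outer limit solves an elliptic equation on each side. Near the wall this is an ordinary differential equation, so $k_\infty$ is smooth on each closed side. For an admissible variation $\varphi$, \eqref{e:lin} gives
$$\int\la\cL k,\bar{\hat\varphi}\ra=\int\la\bar k,\Ric'(\hat\varphi)-\Lambda\hat\varphi\ra+\int\la\Pi Bk,B\hat\varphi\ra\;.$$
The left-hand side tends to zero, since $\|\hat\varphi\|$ is bounded.

We show that the region $\rho\leq1/R$ contributes little to the right-hand side. By Lemma \ref{lem:approx}(ii) and Lemma \ref{lem:hardy}, it contributes at most $C/R+o(1)$ to the first integral. The part where $\rho\geq Rm$ contributes at most $CR^{-1/2}$ to the second integral. The part where $\rho\leq Rm$ contributes $o(1)$ to it: after rescaling, $Bk$ converges weakly to $Bk_*=0$ there, while $B\hat\varphi$ is bounded in $C^1$. Letting first $a$ and then $R$ tend to infinity, we find that $k_\infty$ satisfies \eqref{e:weak}. By Lemma \ref{lem:limit}, $k_\infty=0$.

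Consequently $k_*/(1+r)\in L^2$. By Lemma \ref{lem:TN} and symmetry, $k_*$ is a multiple of $\nabla^2t$. It is orthogonal to $\chi(r)\nabla^2t$, so $k_*=0$. Hence $\int w^2|k|^2\to0$.

Finally, pair $\cL k-\nu Z$ with $k$. The curvature term in $\int\la\Delta_Lk,k\ra$ is at most
$$C\int w|k|\,\bigl(|\nabla k|+w|k|\bigr)\;.$$
Indeed, $|\Rm|\leq Cw^2$ where $r\leq4m$ or $|t|\geq t_0/2$. Elsewhere the obvious orthonormal frame has connection form $\varpi=O(w)$, and we write the curvature as $d\varpi+\varpi\wedge\varpi$ and integrate by parts. A partition of unity with gradient $O(w)$ joins the two estimates. It follows that $\int|\nabla k|^2\to0$. So $\|k\|+|\nu|\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:einstein}]
The balls of radius $c\rho(x)$ about $x$, rescaled to unit size and with the circle unwrapped where necessary, have uniformly bounded geometry. Let $C^{j,1/2}_\rho$ denote the supremum of the scale-invariant H\"older norms on these balls, and put
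$$\|k\|_1=\|k\|+\|k\|_{C^{2,1/2}_\rho}\;,\qquad\|f\|_2=\|f\|_{H^{-1}}+\|\rho^2f\|_{C^{0,1/2}_\rho}\;.$$
Proposition \ref{prop:linear}, Lemma \ref{lem:hardy} and the Schauder estimates give
$$\|k\|_1+|\nu|\leq C\|\cL k-\nu Z\|_2\qquad\text{whenever}\quad\int\la k,Z\ra=0\;.$$
The operator $\cL$ has index zero on invariant tensors. So $(k,\nu)\mapsto\cL k-\nu Z$ has a uniformly bounded inverse on this constrained space.

By Lemma \ref{lem:approx}(i) and \eqref{e:h1}, $\|\Ric(\hat g)-\Lambda\hat g\|_2\leq C\eta$. Let $Q(k)$ be the nonlinear part of the left-hand side of \eqref{e:gauged}. Since the connections of $g$ and $\hat g$ differ by $g^{-1}*\nabla k$, it is a sum of terms of the forms
$$\nabla(k*\nabla k)\;,\qquad\nabla k*\nabla k\;,\qquad\nabla k*\Pi Bk\;,$$
with coefficients depending smoothly on $k$. We have $|\nabla k|\leq C\|k\|_1/\rho$. So \eqref{e:h1} shows that, for $\|k\|_1$ and $\|k'\|_1$ small,
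$$\|Q(k)-Q(k')\|_2\leq C\eta^{-1/2}\bigl(\|k\|_1+\|k'\|_1\bigr)\|k-k'\|_1\;.$$
The contraction mapping theorem now gives a solution of \eqref{e:gauged} with $\|k\|_1\leq C\eta$. It is smooth by elliptic regularity.

It remains to show that $\xi=\Pi Bk$ and $\nu$ vanish when $a$ is large. By the Bianchi identity for $g$,
\begin{equation} \label{e:bianchi}
B_g(\delta_g^*\xi-\nu Z)=0\;,\qquad\text{and also}\qquad\int\la\xi,\omega\ra=0\;.
\end{equation}
These conditions are linear in $(\xi,\nu)$. Suppose that they have non-zero invariant solutions along a sequence with $a\to\infty$, and normalize so that $\|\xi\|+\|\nu Z\|_{L^2}=1$.

Pair the first equation with an invariant one-form $X$ and integrate by parts. Since $|k|\leq C\eta$ and $|\nabla k|\leq C\eta/\rho$, \eqref{e:h1} shows that replacing $g$ by $\hat g$ causes an error $o(1)\|X\|$. So does replacing $\Ric(\hat g)$ by $\Lambda\hat g$. Thus
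\begin{equation} \label{e:test}
\int\la\nabla\xi,\nabla X\ra-\Lambda\int\la\xi,X\ra=2\nu\int\la Z,\delta^*X\ra+o(1)\|X\|\;.
\end{equation}

The outer limit of $\xi$ is therefore annihilated by $\Box$ on each side. It is continuous and orthogonal to $\omega$, so it vanishes by Lemma \ref{lem:vector}. By Lemma \ref{lem:hardy}, $\xi\to0$ in $L^2$.

Next take $X=df$, where $f=t\chi(|t|/t_0)$. Then $\|X\|$ is bounded, as $\nabla^2f=O(w)$. The function $\Delta f=\hat H^{-1}\Delta_{\hat h}f$ is bounded, and it converges away from the wall. By Bochner's formula, the left-hand side of \eqref{e:test} is $\int(\dv\xi)\Delta f+o(1)$. This tends to zero, because $\dv\xi$ tends weakly to zero away from the wall and is bounded in $L^2$. On the right-hand side, $\int\la Z,\nabla^2t\ra$ is comparable to $1/m$. Hence $\|\nu Z\|_{L^2}\to0$.

Finally, taking $X=\xi$ gives $\nabla\xi\to0$ in $L^2$. This contradicts the normalization. So $\xi=0$ and $\nu=0$, and \eqref{e:gauged} says that $\Ric(g)=\Lambda g$.
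\end{proof}

\section{Exotic Einstein four-manifolds}

We now combine Theorem \ref{thm:top} and Theorem \ref{thm:einstein}.

\begin{thm} \label{thm:stable}
Let $Y$ be a closed connected non-orientable smooth four-manifold with $\pi_1(Y)=\Z_2$ and $w_2(Y)=0$. Let $a,b$ be sufficiently large integers such that $a$ is odd, $b\equiv\pm q(Y)\pmod{16}$ and $\frac12\leq a/b\leq2$. Then
$$Y\#n(S^2\times S^2)\;,\qquad\text{where}\quad2n=ab-\chi(Y)\;,$$
has an Einstein metric of positive scalar curvature with an isometric circle action.
\end{thm}
\begin{proof}
The reflection $\alpha\mapsto-\alpha$ has lifts in $\tilde\Gamma$ which preserve $\theta$, and so commute with the circle action. Its mirror is a two-sphere disjoint from $\Sigma$. Over the mirror, each lift acts as a constant element of the circle. Let $\sigma$ be the lift for which this element is $-1$. Then $\sigma^2$ is an element of the circle which is trivial over the mirror. So $\sigma$ is an involution, and it is free. The metric of Theorem \ref{thm:einstein} and the circle action descend to $M_{a,b}/\sigma$.

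The hemisphere $0<\alpha<\pi$ contains $a$ rows of $b$ points of $\Sigma$, and the rows alternate in sign. As $a$ is odd,
$$M_{a,b}/\sigma\cong P_{i,j}\;,\qquad i=\tfrac12(a+1)b\;,\quad j=\tfrac12(a-1)b\;.$$
Since $i-j=b$ and $i+j=ab$, Theorem \ref{thm:top}(ii) completes the proof.
\end{proof}

\begin{cor} \label{cor:exotic}
Let $b\equiv1\pmod{16}$ be sufficiently large, and let $2n+1=b(b+8)$. Then
$$\RP^4\#n(S^2\times S^2)\qquad\text{and}\qquad\RP^4\#K3\#(n-11)(S^2\times S^2)$$
are homeomorphic but not diffeomorphic, and both carry Einstein metrics of positive scalar curvature.
\end{cor}
\begin{proof}
By (A), $q(\RP^4)=\pm1$ and $q(\RP^4\#K3)=\pm9$. Apply Theorem \ref{thm:stable} to $\RP^4$ with the pair $(b+8,b)$, and to $\RP^4\#K3$ with the pair $(b,b+8)$. This gives the metrics. Connected sum with $S^2\times S^2$ does not change $q$, and $9\not\equiv\pm1\pmod{16}$. So the manifolds are not diffeomorphic.

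That they are homeomorphic was observed by Kreck \cite{Kr1}. By Freedman's theorem \cite{Fre}, $K3$ is topologically the connected sum of two $E_8$ manifolds and $3(S^2\times S^2)$. In a non-orientable manifold, the orientation of one $E_8$ summand can be reversed. The two summands together then give $8(S^2\times S^2)$.
\end{proof}

\begin{rem}
1) The same proof applies with $\RP^4$ replaced by any $Y\in\cC$ for which $q(Y)$ is odd, taking $b\equiv q(Y)$ and $2n=b(b+8)-\chi(Y)$.

2) By Theorem \ref{thm:top}(i), both manifolds in Corollary \ref{cor:exotic} are covered by $\#2n(S^2\times S^2)$. So this manifold has two free involutions which are topologically, but not smoothly, conjugate, and each of which preserves an Einstein metric.

3) As $b\to\infty$, the two families of Einstein manifolds collapse to the same space, the quotient of $(S^3,H_0h_0)$ by a reflection.
\end{rem}

\section{An application to harmonic morphisms}

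Recall that a harmonic morphism is a map which pulls back local harmonic functions to harmonic functions.

\begin{thm} \label{thm:hm}
Let $(M_{a,b},g)$ be as in Theorem \ref{thm:einstein}. There is a continuous metric $h$ on $S^3$, smooth away from the $2ab$ critical values of the orbit map $\phi:M_{a,b}\to S^3$, such that $\phi$ is a harmonic morphism over the set where $h$ is smooth. At each critical point, $\phi$ is modelled on the Hopf polynomial $\R^4\to\R^3$.
\end{thm}
\begin{proof}
Write $g=H^{-1}\theta^2+Hh$. Then $\Delta_g(u\circ\phi)=(H^{-1}\Delta_hu)\circ\phi$ for every function $u$, so $\phi$ is a harmonic morphism away from the fixed points (cf.\ \cite{Bry}). In geodesic normal coordinates $y$ at a fixed point, the action is the Hopf action and $g$ is Euclidean up to $O(|y|^2)$. Use the Hopf polynomial of $y$ as a chart on the orbit space. In this chart $h$ is a constant multiple of the Euclidean metric, up to an error which tends to zero at the origin.
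\end{proof}

The loss of smoothness cannot be avoided. The following observation, which may be known to experts, removes the additional curvature hypotheses from the results of \cite{PW} on compact Einstein manifolds.

\begin{prop}
Let $\phi:(M^4,g)\to(N^3,h)$ be a non-constant harmonic morphism between smooth compact orientable Riemannian manifolds. If $g$ is Einstein, then it is flat.
\end{prop}
\begin{proof}
If $\phi$ is submersive, this is part of \cite[Theorem 4.1]{PW}. Otherwise, by \cite[Proposition 3.6]{Pan} (see also the proof of \cite[Theorem 5.1]{PW}), the Einstein constant $\Lambda$ is positive and there is a Killing field tangent to the fibres whose length is the dilation of $\phi$. Thus $g=H^{-1}\theta^2+Hh$, where $H\to\infty$ at the critical points. At a regular point, choose an $h$-unit vector $X$ with $\gamma(X)=0$. Then \eqref{e:KK} gives $\Ric_h(X,X)\geq2\Lambda H$. This is impossible, because $\Ric_h$ is bounded.
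\end{proof}

\end{document}
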